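\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sph}[1]{\mathbb{S}^{#1}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\D}{\mathcal{D}}
\newcommand{\tub}[1]{\langle #1\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\allowdisplaybreaks

\title{Fourier restriction estimates for the sphere with arbitrary weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the measures $\mu$ on $\R^2$ for which the Fourier Extension operator of the unit circle maps $L^r(\sph1)$ to $L^q(\mu)$, where $1<r\le 2$ and $q>\sqrt3\,r'$. This happens if and only if every $\rho\times\rho^2$ rectangle with $\rho\ge1$ has measure $O(\rho^{q/r'})$. The constant $\sqrt3$ is optimal. The analogous characterization holds in $\R^n$ for $q>\max\{r,\frac{n+2}{n}\max\{2,r'\}\}$.
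\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the weighted inequality
\begin{equation}\label{eq:main}
 \int_{\R^n}|\mathcal R^*F|^q\,d\mu\le C\,\|F\|_{L^r(\sph{n-1})}^q
\end{equation}
for the Fourier Extension operator
$$
 (\mathcal R^*F)(z)=\int_{\sph{n-1}}e^{iz\cdot\omega}F(\omega)\,d\sigma(\omega),\qquad z\in\R^n .
$$
Here $\mu$ is a nonnegative Borel measure, and a weight $w$ is identified with the measure $w\,dz$. We denote the least admissible constant by $N_{r,q}(\mu)\in[0,\infty]$ and ask for which $\mu$ it is finite. For Lebesgue measure in the plane the answer is classical \cite{Fef,Zyg}.

\begin{thm}[Fefferman, Zygmund]\label{thm:FZ}
Let $n=2$. Then $N_{r,q}(dz)<\infty$ if and only if $q\ge 3r'$ and $q>4$.
\end{thm}

Power weights were studied by Bloom and Sampson \cite{BS}. Mandel \cite{Man} settled two families of them for all exponents. One of his results contains the following.

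\begin{thm}[Mandel]\label{thm:Man}
Let $n=2$, $1<r\le q<\infty$, $\alpha\ge\beta\ge0$ and $w=(1+|x|)^{-\alpha q}(1+|y|)^{-\beta q}$. Then $N_{r,q}(w)<\infty$ if and only if $\alpha+\beta>\frac2q-\frac12$ and
$$
 2\beta\ge\tfrac2q-\tfrac1{r'}\ \text{ if }\alpha>\tfrac1q,\qquad
 2\beta>\tfrac2q-\tfrac1{r'}\ \text{ if }\alpha=\tfrac1q,\qquad
 \alpha+2\beta\ge\tfrac3q-\tfrac1{r'}\ \text{ if }\alpha<\tfrac1q .
$$
\end{thm}

The displayed conditions come from the Knapp example, which can be tested against any measure. For $\rho\ge1$, a \emph{$\rho$-tube} is a cylinder of radius $\rho$ and length $\rho^2$, of arbitrary position and direction. Put
$$
 [\mu]_s:=\sup\big\{\rho^{-(n-1)s}\mu(T):\ \rho\ge1,\ T\text{ is a $\rho$-tube}\big\}.
$$
The Knapp example gives $[\mu]_{q/r'}\les N_{r,q}(\mu)$. For $q=r=2$, the Mizohata--Takeuchi conjecture proposed that the mass of $\mu$ on thin tubes controls \eqref{eq:main}. This is false \cite{Cai}, even by a power and even for the circle \cite{CFK}. We show that for larger $q$ the mass on $\rho$-tubes decides the question for all measures, and we locate the threshold.

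\begin{thm}\label{thm:main}
Let $n=2$, $1<r\le2$ and $0<q<\infty$.
\begin{itemize}
 \item[(i)] If $q>\sqrt3\,r'$, then every nonnegative Borel measure $\mu$ on $\R^2$ satisfies
 \begin{equation}\label{eq:char}
   N_{r,q}(\mu)\simeq[\mu]_{q/r'},
 \end{equation}
 with constants independent of $\mu$.
 \item[(ii)] If $q<\sqrt3\,r'$, there is a bounded weight $w$ with $[w]_{q/r'}<\infty$ and $N_{r,q}(w)=\infty$.
\end{itemize}
\end{thm}

For $r=2$ the threshold is $q=2\sqrt3$, the geometric mean of the Mizohata--Takeuchi exponent $2$ and the Stein--Tomas exponent $6$.

\begin{rem}\label{rem:main}~
\begin{itemize}
 \item[(a)] The estimate \eqref{eq:char} is global and has no $\eps$-loss. It assumes no symmetry, monotonicity or dimension condition, and $\mu$ may be singular. It is an analogue for $\mathcal R^*$ of Adams' trace theorem for Riesz potentials \cite{Ada}, with tubes in place of balls.
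 \item[(b)] For $q\ge3r'$ the tube condition only says that unit balls have bounded measure, and (i) reduces to Theorem~\ref{thm:FZ}. For the weight of Theorem~\ref{thm:Man} we have
 $$[w]_s\simeq\sup_{\rho\ge1}\rho^{-s}\int_0^\rho(1+x)^{-\alpha q}\,dx\int_0^{\rho^2}(1+y)^{-\beta q}\,dy .$$
 So (i) gives Theorem~\ref{thm:Man} in the range $r\le2$, $q>\sqrt3\,r'$, endpoint cases included. It does not give that theorem for smaller $q$.
 \item[(c)] We do not decide the case $q=\sqrt3\,r'$. For $r=2$, Proposition~\ref{prop:local} shows that in this case \eqref{eq:char} holds on balls of radius $R$ up to a factor $C_\eps R^\eps$.
\end{itemize}
\end{rem}

Our second result covers all dimensions. Let $s_n$ be the positive root of $(n-1)s(s-1)+s=3$, so that $s_2=\sqrt3$ and $s_3=\frac32$.

\begin{thm}\label{thm:main2}
Let $n\ge2$, $1<r<\infty$ and $0<q<\infty$.
\begin{itemize}
 \item[(i)] If $q>r$ and $q>\frac{n+2}{n}\max\{2,r'\}$, then \eqref{eq:char} holds for every nonnegative Borel measure on $\R^n$.
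 \item[(ii)] If $q<s_nr'$, there is a bounded weight $w$ with $[w]_{q/r'}<\infty$ and $N_{r,q}(w)=\infty$.
\end{itemize}
\end{thm}

For $r\le2$, the infimum of the ratios $q/r'$ for which \eqref{eq:char} holds is therefore $1+\frac2n+O(n^{-2})$. We do not know the exact range if $n\ge3$ or $r>2$. The proof of Theorem~\ref{thm:main} also characterizes the space-time measures in Strichartz estimates on the line.

\begin{cor}\label{cor:Schr}
Let $2\sqrt3<q\le6$ and let $\mu$ be a nonnegative Borel measure on $\R^2$. The least constant in
$\int|e^{it\partial_x^2}u_0(x)|^q\,d\mu(x,t)\le C\|u_0\|_2^q$, for $\hat u_0\in C_c^\infty(\R)$, is comparable to
$$
 \sup_{\rho>0,\ v,x_0,t_0\in\R}\rho^{-q/2}\,\mu\big(\{|t-t_0|\le\rho^2,\ |x-x_0-(t-t_0)v|\le\rho\}\big).
$$
\end{cor}

Separate necessary and sufficient conditions on weights in restriction estimates were given by De Carli, Gorbachev and Tikhonov \cite{DGT}. Closer to our results are several local estimates with a loss of $R^\eps$. Carbery, Iliopoulou and Wang \cite{CIW} and Kim and Ko \cite{KK} bound weighted norms in terms of the mass of the weight on tubes. Weights obeying ball conditions are treated in \cite{DLWZ}, and, following work of S.~Wu, in \cite{CGLW,ZZ}. We are not aware of an earlier characterization of all weights in \eqref{eq:main} for $r>1$ outside the unweighted range.

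Theorem~\ref{thm:main2}\,(i) follows from Tao's bilinear estimate \cite{Tao}. We use the summation argument of Tao, Vargas and Vega \cite{TVV}, with orthogonality replaced by a lossless form of the broad--narrow decomposition of Bourgain and Guth \cite{BG}. In the plane this reaches $q>2r'$. The main work is the passage from $2$ to $\sqrt3$. It uses the Furstenberg set theorem of Ren and Wang \cite{RW} together with refined decoupling \cite{GIOW}, a combination introduced into restriction theory by Wang and Wu \cite{WW}. The new ingredient is Proposition~\ref{prop:split}. It splits the wave packets through a typical point into a part that can be estimated by parabolic rescaling and a part of small energy.

\section{Preliminaries}

Throughout, $d=n-1$, points are written $z=(x,t)\in\R^d\times\R$, and $s=q/r'$.

\subsection*{Graphs and rescaling}
Fix a small $\eps_0>0$. Let $\Phi$ be the class of smooth real functions $\phi$ on $[-4,4]^d$ with $\phi(0)=0$, $\nabla\phi(0)=0$ and $|\partial^\alpha(\phi-\frac12|\xi|^2)|\le\eps_0\,\alpha!$ for $|\alpha|\ge2$. For $f$ supported in $[-2,2]^d$ put
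$$
 Ef(x,t)=E_\phi f(x,t):=\int e^{i(x\cdot\xi+t\phi(\xi))}f(\xi)\,d\xi .
$$
All constants will be uniform in $\phi\in\Phi$. A \emph{slanted tube} with parameters $\rho\ge1$ and $|v|_\infty\le10$ is a translate of $\{|t|\le\rho^2,\ |x+tv|_\infty\le\rho\}$. Let $\tub\mu_s$ be the supremum of $\rho^{-ds}\mu(T)$ over all slanted tubes $T$. Then $\tub\mu_s\les[\mu]_s$.

For small $\ell$, the function $\ell^{-2}(1-\sqrt{1-\ell^2|\xi|^2})$ belongs to $\Phi$. We cover the sphere by finitely many small caps and make a linear change of variables for each. In this way the upper bound in \eqref{eq:char} follows from
\begin{equation}\label{eq:graph}
 \int|Ef|^q\,d\mu\les\tub\mu_s\|f\|_r^q\qquad\text{for }\phi\in\Phi,\ \supp f\subset[-1,1]^d .
\end{equation}

Let $\xi_0\in[-2,2]^d$ and $0<\ell\le\frac12$. Set $\tilde f(\xi)=f(\xi_0+\ell\xi)$ and
$$
 \tilde\phi(\xi)=\ell^{-2}\big(\phi(\xi_0+\ell\xi)-\phi(\xi_0)-\ell\xi\cdot\nabla\phi(\xi_0)\big),\qquad
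 L(x,t)=\big(\ell(x+t\nabla\phi(\xi_0)),\ell^2t\big).
$$
Then $\tilde\phi\in\Phi$. The preimage under $L$ of a slanted tube with parameters $(\rho,v)$ is one with parameters $(\rho/\ell,\nabla\phi(\xi_0)+\ell v)$. Hence
\begin{equation}\label{eq:scale}
 |E_\phi f|=\ell^d\,|E_{\tilde\phi}\tilde f|\circ L,\qquad \|\tilde f\|_2=\ell^{-d/2}\|f\|_2,\qquad \tub{L_*\mu}_s\le\ell^{-ds}\tub\mu_s .
\end{equation}
Translating $\mu$ amounts to multiplying $f$ by a unimodular function.

If the spectrum of a bounded function $G$ lies in a ball of radius $K$ and $p\ge1$, then $|G|^p\les|G|^p*K^n(1+K|\cdot|)^{-100n}$. We call this \emph{local constancy}. It implies
\begin{equation}\label{eq:lc}
 \int|G|^p\,d\mu\les K^n\sup_z\mu\big(B(z,1/K)\big)\,\|G\|_p^p .
\end{equation}
Two functions supported in $[-1,1]^d$ are called \emph{separated} if their supports have distance at least $\frac13$.

\begin{thm}[{Tao \cite[Theorem 1.1 and Section 9]{Tao}}]\label{thm:Tao}
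Let $p>\frac{2(n+2)}n$ and let $\eps_0$ be small enough. Then $\|Ef_1\,Ef_2\|_{L^{p/2}(\R^n)}\les\|f_1\|_2\|f_2\|_2$ for all separated $f_1,f_2$.
\end{thm}

\subsection*{Wave packets}
For the rest of this section $n=2$. Fix a real $\psi\in C_c^\infty((-1,1))$ with $\sum_{j\in\Z}\psi(\cdot-j)^2=1$. For large $R$ and $k=(\xi_k,x_k)\in R^{-1/2}\Z\times R^{1/2}\Z$, let
$$
 \psi_k(\xi)=(2\pi)^{-1/2}R^{1/4}\psi\big(R^{1/2}(\xi-\xi_k)\big)e^{-ix_k\xi},\qquad v_k=\phi'(\xi_k).
$$
These functions form a Parseval frame. So $f=\sum c_k\psi_k$ with $c_k=\langle f,\psi_k\rangle$ and $\sum|c_k|^2=\|f\|_2^2$, and $\|\sum b_k\psi_k\|_2^2\le\sum|b_k|^2$ for all coefficients $b_k$. Integration by parts gives, for every $N$,
\begin{equation}\label{eq:wp}
 |E\psi_k(x,t)|\les_N R^{-1/4}\big(1+R^{-1/2}|x+tv_k-x_k|\big)^{-N}\qquad(|t|\le2R).
\end{equation}
The line $x+tv_k=x_k$ is the \emph{axis} of the packet. We use the refined decoupling inequality \cite[Theorem 4.2]{GIOW}, obtained independently by Du and Zhang, in the following form.

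\begin{thm}[Guth--Iosevich--Ou--Wang]\label{thm:RD}
Let $f=\sum_{k\in\mathcal K}c_k\psi_k$ be a finite sum with $c_*\le|c_k|\le2c_*$. Let $Y\subset[-10R,10R]\times[-2R,2R]$ be measurable, and suppose that each point of $Y$ is within distance $R^{1/2+\eps}$ of at most $M$ of the axes, where $M\ge1$. Then
$$\int_Y|Ef|^6\,dz\les_\eps R^\eps M^2c_*^6\,\#\mathcal K .$$
\end{thm}

\subsection*{Incidences}
Let $\Omega=[-8,8)^2$. For dyadic $\delta\le1$, let $\D_\delta$ be the family of dyadic squares of side $\delta$ in $\Omega$, and let $\D_{[\delta,1]}$ be the family of those with side in $[\delta,1]$. The side of $Q$ is $\ell(Q)$. A nonempty family $\mathcal P\subset\D_\delta$ is a \emph{$(\delta,u,K)$-set} if each $Q\in\D_{[\delta,1]}$ contains at most $K\ell(Q)^u\,\#\mathcal P$ of its members.

We use two copies of $\Omega$, one for points $(x,t)$ and one for the parameters $(v,a)$ of lines $x+tv=a$. For $P\in\D_\delta$, let $\mathcal I(P)$ be the family of all $S\in\D_\delta$ such that $|x+tv-a|\le\delta$ for some $(x,t)\in P$ and $(v,a)\in S$. Note that $\#\mathcal I(P)\les\delta^{-1}$.

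\begin{thm}[{Ren--Wang \cite[Theorem 4.1]{RW}}]\label{thm:RW}
Let $0<b\le1$, $0<u\le2$ and $\eps>0$. There is $c>0$ such that the following holds for all small $\delta$. Let $\mathcal P$ be a $(\delta,u,\delta^{-c})$-set. For each $P\in\mathcal P$, let $\mathcal S(P)\subset\mathcal I(P)$ be a $(\delta,b,\delta^{-c})$-set with at least $M$ members. Then
$$
 \#\bigcup_{P\in\mathcal P}\mathcal S(P)\ge M\,\delta^{\eps-\min\{u,\frac{u+b}2,1\}} .
$$
\end{thm}

In \cite{RW} the points lie in the unit square, the slopes lie in $[-1,1]$, the tubes meet $P$, and $\#\mathcal S(P)\simeq M$. The form above follows by pigeonholing, a fixed affine change of coordinates, and a translation of all lines by $O(\delta)$.

\section{Proof of Theorem~\ref{thm:main} -- Sufficient conditions}\label{sec:suff}

We first prove a local estimate with an $\eps$-loss (Proposition~\ref{prop:local}). We then convert it into a global bilinear estimate with room in the exponent (Lemma~\ref{lem:bil}). That room removes the loss (Proposition~\ref{prop:lin}).

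Until Proposition~\ref{prop:lin} we assume $n=2$ and $\sqrt3\le s\le3$, and we put
$$
 u_*:=1+\frac1s,\qquad \gamma:=\frac{2s-1}{s-1}.
$$
Note that $u_*<s$. In the next result, $m$ will later describe where $Ef$ is large, and $\nu$ will be the distribution of the energy of $f$ over lines.

\begin{prop}\label{prop:split}
Let $0\le u\le u_*$ and $\eps>0$. There is $c>0$ such that the following holds for all small dyadic $\delta$. Let $m,\nu$ be measures on $\Omega$ of mass at most $1$, with $m(Q)\le\delta^{-c}\ell(Q)^u$ for all $Q\in\D_{[\delta,1]}$. Put
$$g(S):=\nu(S)^{1/\gamma}\ell(S)^{2\eps}.$$
Then for all $P\in\D_\delta$ outside a family of total $m$-measure at most $\delta^c$, there is a cover of $\mathcal I(P)$ by pairwise disjoint squares, divided into families $\mathcal A(P)\subset\D_{[\delta,1]}$ and $\mathcal B(P)\subset\D_\delta$, such that
$$
 \sum_{S\in\mathcal A(P)}g(S)\le\delta^c,\qquad \sum_{S\in\mathcal B(P)}\nu(S)\le\delta^{u/u_*-\eps}.
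$$
\end{prop}

\begin{proof}
For $u=0$ take $\mathcal B(P)=\mathcal I(P)$. Let $u>0$, and call $P$ \emph{bad} if it has no such cover. If the claim fails, there is a sequence of configurations with $c\to0$ and $\delta\to0$ in which the bad squares have $m$-measure greater than $\delta^c$. The symbol $o(1)$ refers to this sequence.

Define $G(S)=\delta^{-c}g(S)$ if $\ell(S)>\delta$, and
$$G(S)=\min\{\delta^{-c}g(S),\ \delta^{\eps-u/u_*}\nu(S)\}\qquad\text{if }\ell(S)=\delta .$$
If $P$ is bad, every disjoint dyadic cover of $\mathcal I(P)$ has $\sum G(S)>1$. By Frostman's lemma (Lemma~\ref{lem:Frost}) there is a probability measure $\pi_P$ on the centres of the squares in $\mathcal I(P)$ with
\begin{equation}\label{eq:pi}
 \pi_P(S)\le G(S)\qquad\text{for all }S\in\D_{[\delta,1]} .
\end{equation}
Apply Lemma~\ref{lem:pig} to the measures $\pi_P$, with the bad squares weighted proportionally to $m(P)$. We obtain sets $\Gamma_P$, exponents $\beta(y)$ for rational $y\in(0,1]$, and $b=\inf_y\beta(y)/y$. There is a family $\mathcal P$ of bad squares, of total $m$-measure $\delta^{o(1)}$, on which $\pi_P(\Gamma_P)\ge\delta^{o(1)}$ uniformly.

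Fix $y$, and let $\delta_y\simeq\delta^y$ be as in that lemma. For $P\in\mathcal P$, let $\mathcal S(P)$ consist of the squares in $\D_{\delta_y}$ that meet $\Gamma_P$. Each of them has $\pi_P$-measure $\delta^{\beta(y)+o(1)}$, and together they have measure $\delta^{o(1)}$. Hence
$$\#\mathcal S(P)=\delta^{-\beta(y)+o(1)},$$
and by \eqref{eq:frost} the family $\mathcal S(P)$ is a $(\delta_y,b,\delta^{-o(1)})$-set. Moreover $\mathcal S(P)\subset\mathcal I(P')$, where $P'\in\D_{\delta_y}$ is the ancestor of $P$. This gives $\beta(y)\le y$, while \eqref{eq:pi} gives $\beta(y)\ge2\eps y$. Since $y$ is arbitrary, $0<b\le1$.

By dyadic pigeonholing, select ancestors $P'$ that carry comparable amounts of $m|_{\bigcup\mathcal P}$, with total $\delta^{o(1)}$. They form a $(\delta_y,u,\delta^{-o(1)})$-set. Choose one descendant $P\in\mathcal P$ of each, and let $\mathcal S$ be the union of the corresponding families $\mathcal S(P)$. Theorem~\ref{thm:RW} at scale $\delta_y$ gives
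\begin{equation}\label{eq:count}
 \#\mathcal S\ge\delta^{-\beta(y)-\kappa y+o(1)},\qquad \kappa:=\min\{u,\tfrac{u+b}2,1\}.
\end{equation}

By \eqref{eq:pi}, each $S\in\mathcal S$ has $\nu(S)\ge\delta^{\gamma\beta(y)+o(1)}$. As $\nu$ has mass at most $1$, \eqref{eq:count} yields $(\gamma-1)\beta(y)\ge\kappa y$. Taking the infimum over $y$, we get $b\ge(1-\frac1s)\kappa$. If $\kappa=\frac{u+b}2$, then $2\kappa\ge u+(1-\frac1s)\kappa$, that is,
$$\kappa\ge u/u_* .$$
The same inequality is obvious if $\kappa=u$ or $\kappa=1$.

On the other hand, for $y=1$ the second term in the definition of $G$ gives $\nu(S)\ge\delta^{\beta(1)+u/u_*-\eps+o(1)}$ for $S\in\mathcal S$. With \eqref{eq:count} this yields $\kappa\le u/u_*-\eps$, a contradiction.
\end{proof}

Let $A(R)$ be the least constant such that
$$
 \int_{|t|\le R}|Ef|^{2s}\,d\mu\le A(R)\,\tub\mu_s\,\|f\|_2^{2s}
$$
for all $\phi\in\Phi$, all $\mu$, and all $f$ supported in $[-1,1]$. The function $A$ is nondecreasing. Local constancy, Plancherel's theorem in $x$ and $|Ef|\les\|f\|_2$ give $A(R)\les R$ for $R\ge1$.

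Suppose that $\tub\mu_s\le1$ and that $f$ is supported in a subinterval of $[-2,2]$ of length $O(\ell)$, where $\ell\le1$. Splitting this interval into $O(1)$ parts and using \eqref{eq:scale}, we obtain
\begin{equation}\label{eq:ind}
 \int_{|t-t_0|\le R}|Ef|^{2s}\,d\mu\les A(R\ell^2)\,\|f\|_2^{2s}.
\end{equation}
A ball of radius $\rho\ge1$ is covered by $O(\rho^{1/2})$ vertical tubes of width $\rho^{1/2}$. So $\tub\mu_s\le1$ also implies
\begin{equation}\label{eq:ball}
 \mu(B(z,\rho))\les\rho^{(1+s)/2}.
\end{equation}

\begin{prop}\label{prop:local}
If $\sqrt3\le s\le3$, then $A(R)\les_\eps R^\eps$ for all $R\ge1$ and $\eps>0$.
\end{prop}

\begin{proof}
Put $q=2s$ and $\eta=\limsup_{R\to\infty}\log A(R)/\log R\le1$. Assume that $\eta>0$ and set $\eps=\eta/10$. We work along a sequence $R\to\infty$ with $A(R)=R^{\eta+o(1)}$, and pass to subsequences freely. We write $X\lessapprox Y$ for $X\le R^{o(1)}Y$. Then $A(\rho)\lessapprox\rho^\eta$ uniformly for $1\le\rho\le R$.

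\smallskip
\emph{Step 1: Normalization.}
Choose $\phi,\mu,f$ with $\tub\mu_s\le1$, $\|f\|_2\le1$ and $\int_{|t|\le R}|Ef|^qd\mu\gtrapprox R^\eta$. Expand $f$ into wave packets at scale $R$. Let $f_j$ collect the packets with $jR\le x_k<(j+1)R$, and let $e_j$ be the sum of their $|c_k|^2$. By \eqref{eq:wp}, $Ef_j$ decays rapidly in the region $|t|\le R$, $|x-jR|\ge5R$. Hence
$$
 R^\eta\lessapprox1+\sum_j\int_{|t|\le R,\ |x-jR|\le5R}|Ef_j|^q\,d\mu .
$$
Since $\sum e_j^s\le1$, we may pass to a single $f_j$, translate it and normalize it. So we may assume that $\mu$ is supported in $[-5R,5R]\times[-R,R]$ and that $f=\sum_{k\in\mathcal K}c_k\psi_k$, where $0\le x_k<R$, $\sum|c_k|^2\le1$ and $\supp\psi_k\subset[-2,2]$. There are $O(R)$ packets. We discard those with $|c_k|<R^{-10}$. By the triangle inequality we may then assume $c_*\le|c_k|\le2c_*$.

Let $\nu$ be the measure on $\Omega$ with mass $|c_k|^2$ at the point $(v_k,x_k/R)$. Let $\Delta$ be the dyadic number in $[R^{\eps-1/2},2R^{\eps-1/2})$. Call $S\in\D_{[\Delta,1]}$ \emph{heavy} if $\nu(S)>R^\eps\ell(S)^{3-u_*}$. A heavy square has side at most $R^{-\eps/2}$. Sort the packets by the side of the largest heavy square containing their point, with one more class for those in no heavy square. There are $O(\log R)$ classes. We keep one of them, and redefine $f$, $\mathcal K$ and $\nu$ accordingly, so that still
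\begin{equation}\label{eq:extr}
 \int|Ef|^q\,d\mu\gtrapprox R^\eta .
\end{equation}
Then one of the following holds.
\begin{itemize}
 \item[(H)] There is a dyadic $\delta\in[\Delta,R^{-\eps/2}]$ such that each $S\in\D_\delta$ has $\nu(S)=0$ or $\nu(S)\ge\delta^{3-u_*}$.
 \item[(L)] $\nu(S)\le R^\eps\ell(S)^{3-u_*}$ for all $S\in\D_{[\Delta,1]}$.
\end{itemize}

Let $m$ be the probability measure on $\Omega$ obtained by normalizing $|Ef|^qd\mu$ and pushing it forward under $z\mapsto z/R$. Apply Lemma~\ref{lem:pig} to the single measure $m$ at scale $\Delta$. We get a set $Z\subset\supp m$ with $m(Z)\gtrapprox1$, exponents $\beta(y)$, and $u=\inf_y\beta(y)/y$, such that
\begin{equation}\label{eq:mZ}
 m(Z\cap Q)\lessapprox\ell(Q)^u\qquad\text{for }Q\in\D_{[\Delta,1]} .
\end{equation}
To contradict \eqref{eq:extr}, it suffices to find a set $Y$ and a fixed $c'>0$ with
\begin{equation}\label{eq:goal}
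 m(Y)\gtrapprox1,\qquad\int_{RY}|Ef|^q\,d\mu\lessapprox R^{\eta-c'} .
\end{equation}

\smallskip
\emph{Step 2: Splitting $Ef$.}
Let $\delta\ge\Delta$ be dyadic and at most a fixed negative power of $R$. It will be chosen in Steps 3 and 4. By \eqref{eq:mZ}, Proposition~\ref{prop:split} applies to $m|_Z$ and $\nu$, with exponent $\min\{u,u_*\}$. Let $\mathcal G$ consist of the nonexceptional squares $P\in\D_\delta$ that meet $Z$, and let $Y$ be their union. Then $m(Y)\ge m(Z)-\delta^c\gtrapprox1$.

For a square $S$, let $f_S$ be the sum of the $c_k\psi_k$ with $(v_k,x_k/R)\in S$. For $P\in\mathcal G$ we have
\begin{equation}\label{eq:dec}
 Ef=\sum_{S\in\mathcal A(P)}Ef_S+\sum_{S\in\mathcal B(P)}Ef_S+O(R^{-10})\qquad\text{on }RP\cap\supp\mu .
\end{equation}
Indeed, each omitted packet satisfies $|x+tv_k-x_k|>R\delta\ge R^{1/2+\eps}$ on $RP$.

For $S\in\D_{[\delta,1]}$, the function $f_S$ is supported in an interval of length $O(\ell(S))$, and $\|f_S\|_2^2\le\nu(S)$. Let $\nu(S)>0$. Using \eqref{eq:ind}, $(q-1)/\gamma=s-1$ and $\eps(q-1)\le\eta$, we get
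$$
 g(S)^{1-q}\int|Ef_S|^q\,d\mu\lessapprox\nu(S)^{1-s}\ell(S)^{-2\eps(q-1)}\big(R\ell(S)^2\big)^\eta\nu(S)^s\le R^\eta\nu(S).
$$
Suppose that families $\mathcal C(P)\subset\D_{[\delta,1]}$ satisfy $\sum_{S\in\mathcal C(P)}g(S)\le\Lambda$ for all $P\in\mathcal G$. H\"older's inequality gives
\begin{equation}\label{eq:hold}
 \sum_{P\in\mathcal G}\int_{RP}\Big|\sum_{S\in\mathcal C(P)}Ef_S\Big|^q d\mu
 \le\Lambda^{q-1}\sum_{\substack{S\in\D_{[\delta,1]}\\ \nu(S)>0}}g(S)^{1-q}\int|Ef_S|^q\,d\mu\lessapprox\Lambda^{q-1}R^\eta .
\end{equation}
With $\mathcal C=\mathcal A$ and $\Lambda=\delta^c$, this shows that the first sum in \eqref{eq:dec} satisfies the bound in \eqref{eq:goal}. It remains to treat the second sum.

\smallskip
\emph{Step 3: The case $u<u_*$.}
Choose a rational $y$ with $\beta(y)\le(u+\eps)y$, and take $\delta=\Delta_y$. Each square in $\mathcal G$ has $m$-measure $\gtrapprox\delta^{u+\eps}$, so $\#\mathcal G\lessapprox\delta^{-u-\eps}$. The square $RP$ has height $R\delta$. Thus \eqref{eq:ind} with $\ell=1$ gives
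$$
 \sum_{P\in\mathcal G}\int_{RP}\Big|\sum_{S\in\mathcal B(P)}Ef_S\Big|^qd\mu
 \lessapprox\delta^{-u-\eps}(R\delta)^\eta\,\delta^{s(u/u_*-\eps)}\le R^\eta\delta^{\eta-4\eps},
$$
where we used $u_*<s\le3$. This proves \eqref{eq:goal}.

\smallskip
\emph{Step 4: The case $u\ge u_*$ and} (H).
Take $\delta$ from (H). Since $(3-u_*)(1-\frac1\gamma)=1$, each $S\in\D_\delta$ satisfies $g(S)\le\nu(S)\delta^{2\eps-1}$. Hence
$$\sum_{S\in\mathcal B(P)}g(S)\le\delta^{1-\eps}\delta^{2\eps-1}=\delta^\eps .$$
Now \eqref{eq:hold} with $\mathcal C=\mathcal B$ proves \eqref{eq:goal}.

\smallskip
\emph{Step 5: The case $u\ge u_*$ and} (L).
Here we do not split $Ef$. For $z=(x,t)$, let $e(z)$ be the $\nu$-measure of $\{(v,a):|x+tv-a|\le\Delta\}$. By \eqref{eq:mZ}, (L) and Lemma~\ref{lem:inc},
$$\int_Ze\,dm\lessapprox R^{\eps/2}\Delta .$$
So the set $Y=\{z\in Z:e(z)\le R^\eps\Delta\}$ has $m(Y)\gtrapprox1$. Let $Y^+$ be the $R^{1/2}$-neighbourhood of $RY$. Each point of $Y^+$ is within distance $R^{1/2+\eps/2}$ of at most $M=R^\eps\Delta c_*^{-2}$ axes. If $M<1$, then $Ef=O(R^{-10})$ on $RY$ and we are done. Otherwise, local constancy, Theorem~\ref{thm:RD} and $c_*^2\,\#\mathcal K\le1$ give
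$$
 \int_{RY}|Ef|^6\,d\mu\les\int_{Y^+}|Ef|^6\,dz+R^{-10}\les R^{3\eps}\Delta^2\simeq R^{5\eps-1}.
$$
By H\"older's inequality and \eqref{eq:ball},
$$
 \int_{RY}|Ef|^{2s}\,d\mu\les R^{(5\eps-1)\frac s3}\,R^{\frac{1+s}2(1-\frac s3)}\le R^{5\eps+\frac{3-s^2}6}\le R^{\eta/2}.
$$
The last inequality is where $s\ge\sqrt3$ is needed. So \eqref{eq:goal} holds in every case, and therefore $\eta\le0$.
\end{proof}

The next lemma passes to a global estimate by the $TT^*$ argument of Tomas and Bourgain \cite{Bou}.

\begin{lem}\label{lem:weak}
Let $\sqrt3\le s\le3$, $\supp f\subset[-1,1]$ and $\|f\|_2\le1$. Then for all $\lambda,\eps>0$,
$$\mu(\{|Ef|>\lambda\})\les_\eps\lambda^{-2s-\eps}\tub\mu_s .$$
\end{lem}

\begin{proof}
We may assume $\tub\mu_s=1$ and $\lambda\le2$. Let $X$ be a bounded Borel subset of $\{|Ef|>\lambda\}$. Put $X_j=X\cap\{jR\le t<(j+1)R\}$ and
$$h_j(\xi)=\int_{X_j}\frac{Ef}{|Ef|}\,e^{-i(x\xi+t\phi(\xi))}\,d\mu(x,t),\qquad|\xi|\le1 .$$
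Then $\lambda\mu(X)\le\|\sum_jh_j\|_2$. By duality and H\"older's inequality, $\|h_j\|_2^2\le A(R)^{1/s}\mu(X_j)^{2-1/s}$. For $|j-k|\ge2$, van der Corput's lemma gives $|\langle h_j,h_k\rangle|\les R^{-1/2}\mu(X_j)\mu(X_k)$. Thus
$$\lambda^2\mu(X)^2\les A(R)^{1/s}\mu(X)^{2-1/s}+R^{-1/2}\mu(X)^2 .$$
Take $R=C\lambda^{-4}$ with $C$ large, absorb the last term, and apply Proposition~\ref{prop:local}.
\end{proof}

For $s>\sqrt3$ we can apply this lemma with the smaller parameter $\sqrt3$. For two separated functions this leads to a gain.

\begin{lem}\label{lem:bil}
Let $\sqrt3<s\le3$. There is $p<2s$ such that
\begin{equation}\label{eq:bil}
 \mu\big(\{\min\{|Ef_1|,|Ef_2|\}>\lambda\}\big)\les\lambda^{-p}\qquad(\lambda>0)
\end{equation}
whenever $\tub\mu_s\le1$ and $f_1,f_2$ are separated with $\|f_1\|_2,\|f_2\|_2\le1$.
\end{lem}

\begin{proof}
Let $X$ be the set in \eqref{eq:bil}, and put $s_0=\sqrt3$. We claim that there is $\theta<\min\{s-1,s_0\}$ such that
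\begin{equation}\label{eq:trans}
 \mu(X\cap T)\les\lambda^{-2}\rho^\theta
\end{equation}
for every slanted tube $T$ with parameters $(\rho,v)$. We may assume that $\rho$ is large and that $T$ is centred at the origin. For one of the two functions, call it $f$, we have $|\phi'-v|\ge\frac1{12}$ on its support.

Expand $f$ into wave packets at scale $R=\rho^2$, and cut $T$ into pieces $B$ of height $\rho$. Let $f_B$ collect the packets whose axis passes within $\rho^{1+\eps}$ of $B$. Then $Ef=Ef_B+O(\rho^{-10})$ on $B$. The axes are transversal to $T$, so each packet occurs in $O(\rho^\eps)$ of the $f_B$. Hence $\sum_B\|f_B\|_2^2\les\rho^\eps$. By H\"older's inequality, \eqref{eq:ind}, \eqref{eq:ball} and Proposition~\ref{prop:local},
$$
 \int_T|Ef|^2\,d\mu\les1+\sum_B\mu(B)^{1-\frac1s}A(\rho)^{\frac1s}\|f_B\|_2^2\les\rho^\theta,\qquad\theta=(s-1)\frac{s+1}{2s}+2\eps .
$$
For small $\eps$ we have $\theta<s-1$ and $\theta\le\frac43+2\eps<s_0$. This proves \eqref{eq:trans}.

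Put $\tau=\frac{s-s_0}{s-\theta}\in(0,1)$. The bounds $\mu(T)\le\rho^s$ and \eqref{eq:trans} give
$$\mu(X\cap T)\les\rho^{s(1-\tau)}(\lambda^{-2}\rho^\theta)^\tau=\lambda^{-2\tau}\rho^{s_0}.$$
So $\tub{\mu|_X}_{s_0}\les\lambda^{-2\tau}$. Lemma~\ref{lem:weak}, applied to $\mu|_X$ with parameter $s_0$, gives $\mu(X)\les_{\eps'}\lambda^{-2s_0-2\tau-\eps'}$ for every $\eps'>0$. Since $s-\theta>1$, we have $\tau<s-s_0$, and the claim follows.
\end{proof}

The last step works in every dimension.

\begin{prop}\label{prop:lin}
Let $n\ge2$, $1<r<q<\infty$ and $s=q/r'>1$. Suppose that for some $p<\min\{q,2s\}$ the estimate \eqref{eq:bil} holds for all $\phi\in\Phi$, all $\mu$ with $\tub\mu_s\le1$, and all separated $f_1,f_2$ in the unit ball of $L^2$. Then \eqref{eq:graph} holds.
\end{prop}

\begin{proof}
We may assume that $\tub\mu_s\le1$ and that $f$ is supported in a dyadic cube $U_3$ of side $2^{-3}$. Write $I\sim_jJ$ if $I,J\subset U_3$ are dyadic cubes of side $2^{-j}$ that have disjoint closures and lie in a common cube of side $6\cdot2^{-j}$. Put $f_I=f\ind_I$ and
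$$B_j=\max_{I\sim_jJ}\min\{|Ef_I|,|Ef_J|\},$$
with $\max\emptyset=0$. We claim that pointwise
\begin{equation}\label{eq:pt}
 |Ef|\le6^d\sum_{j\ge4}B_j .
\end{equation}

Fix $z$. We construct sets $U_3\supset U_4\supset\dots$, where $U_j$ is a union of dyadic cubes of side $2^{-j}$ and lies in a cube of side $3\cdot2^{-j}$. Given $U_{j-1}$, consider its at most $6^d$ dyadic subcubes of side $2^{-j}$. Choose one, $I$, that maximizes $|Ef_I(z)|$. Let $U_j$ be the union of those whose closure meets the closure of $I$. Each remaining subcube $J$ satisfies $I\sim_jJ$, and so $|Ef_J(z)|\le B_j(z)$ by the choice of $I$. Therefore
$$|Ef_{U_{j-1}}(z)|\le|Ef_{U_j}(z)|+6^dB_j(z).$$
Since $|U_j|\to0$, iteration gives \eqref{eq:pt}.

We have $q-s=q/r>1$ and $s>1$. So we can choose $q_1$ with
$$\max\{p,s+1\}<q_1<\min\{q,2s\}.$$
Define $r_1>r$ by $q_1=sr_1'$. Since $|Ef_i|\les1$, the estimate \eqref{eq:bil} implies the corresponding strong bound in $L^{q_1}(\mu)$. Let $I\sim_jJ$ and $V=2^{-jd}$. Rescaling their common cube by \eqref{eq:scale}, we get
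$$\int\min\{|Ef_I|,|Ef_J|\}^{q_1}\,d\mu\les V^{\frac{q_1}2-s}\,\|f_{I\cup J}\|_2^{q_1}.$$
Now let $|f|\le\ind_H$ for a measurable set $H$. Each $I$ is paired with $O(1)$ cubes $J$, so
\begin{align*}
 \int B_j^{q_1}\,d\mu&\les V^{\frac{q_1}2-s}\,|H|\,\min\{V,|H|\}^{\frac{q_1}2-1}\\
 &=|H|^{q_1-s}\min\Big\{\Big(\frac V{|H|}\Big)^{q_1-s-1},\Big(\frac{|H|}V\Big)^{s-\frac{q_1}2}\Big\}.
\end{align*}
Both exponents in the last minimum are positive, and $q_1-s=q_1/r_1$. Summing in \eqref{eq:pt} gives $\|Ef\|_{L^{q_1}(\mu)}\les|H|^{1/r_1}$. Thus $E:L^{r_1,1}\to L^{q_1}(\mu)$ is bounded.

Trivially $E:L^1\to L^\infty(\mu)$. The point $(\frac1r,\frac1q)$ lies on the open segment between $(\frac1{r_1},\frac1{q_1})$ and $(1,0)$. Real interpolation \cite[Theorem 5.3.1]{BL} gives $E:L^{r,q}\to L^q(\mu)$, and $L^r\subset L^{r,q}$ because $r<q$.
\end{proof}

\medskip
\noindent\textbf{Proof of Theorem~\ref{thm:main} -- sufficient conditions.}
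Here $s=q/r'>\sqrt3$ and $q\ge2s>r$. If $s\le3$, Lemma~\ref{lem:bil} supplies the hypothesis of Proposition~\ref{prop:lin}. If $s>3$, then $\tub\mu_3\les\tub\mu_s$, because a slanted tube is covered by $O(\rho^3)$ unit squares. In that case we use Lemma~\ref{lem:bil} with parameter $3$. In both cases \eqref{eq:graph} holds, and hence $N_{r,q}(\mu)\les[\mu]_s$. \qed

\section{Proof of Theorem~\ref{thm:main} -- Necessary conditions}

Lemma~\ref{lem:Knapp} gives the lower bound in \eqref{eq:char}, and Lemma~\ref{lem:lattice} gives Theorem~\ref{thm:main}\,(ii). We prove both for all $n\ge2$, $1<r<\infty$ and $0<q<\infty$.

\begin{lem}\label{lem:Knapp}
$[\mu]_s\les N_{r,q}(\mu)$.
\end{lem}

\begin{proof}
Let $T$ be a $\rho$-tube with centre $z_0$ and direction $\omega_0$. Put $F(\omega)=e^{-iz_0\cdot\omega}\ind_{|\omega-\omega_0|\le c/\rho}$ with $c$ small. For $z\in T$ and $\omega\in\supp F$ we have $|(z-z_0)\cdot(\omega-\omega_0)|\les c$. So $|\mathcal R^*F|\gtrsim\rho^{-d}$ on $T$, while $\|F\|_r\simeq\rho^{-d/r}$.
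\end{proof}

The second example is the lattice solution of the Schr\"odinger equation from \cite{BBCRV}, which is also used in \cite{CGLW}. As in \cite{CFK}, we place it on a very small cap, where the sphere is close to a paraboloid. Our problem is invariant under parabolic scaling, so this costs nothing.

\begin{lem}\label{lem:lattice}
If $s<s_n$, there is a weight $0\le w\le1$ with $[w]_s\le1$ and $N_{r,q}(w)=\infty$.
\end{lem}

\begin{proof}
Put $b=1+d\max\{s-1,0\}$, so that $1\le b<3$ and $ds<d+2$. Let $a$ be a large integer, define $R$ by $a^3=R^{(3-b)/2}$, and put $\ell=R^{-n}$. For a small constant $c$, let
\begin{align*}
 H&=\big\{\xi\in\R^d:\ \dist(\xi_1,\{\tfrac1a,\tfrac2a,\dots,1\})\le cR^{-1},\ \ |\xi_i|\le cR^{-1/2}\ (i\ge2)\big\},\\
 U&=\big\{(x,t):\ x_1,t\in[0,R],\ \dist(x_1,2\pi a\Z)\le c,\\
 &\hspace{24mm}\dist(t,2\pi a^2\Z)\le c,\ \ |x_i|\le R^{1/2}\ (i\ge2)\big\}.
\end{align*}
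Then $|H|\simeq aR^{-(d+1)/2}$ and $|U|\simeq R^{(b+d)/2}$. Let $F$ be the indicator function of $\{(\ell\xi,-\sqrt{1-\ell^2|\xi|^2}):\xi\in H\}$. Let
$$\tilde U=\{(x/\ell,\,2t/\ell^2):(x,t)\in U\},\qquad w=\ell^{\,d+2-ds}\,\ind_{\tilde U}\le1 .$$

For $z\in\tilde U$ and $\omega\in\supp F$ we have
$$z\cdot\omega=-2t\ell^{-2}+x\cdot\xi+t|\xi|^2+O(\ell^2R),\qquad x\cdot\xi+t|\xi|^2\in2\pi\Z+O(c).$$
Thus $|\mathcal R^*F|\gtrsim\ell^d|H|$ on $\tilde U$. Since $\int w\simeq\ell^{-ds}|U|$ and $\|F\|_r^r\simeq\ell^d|H|$, it follows that
\begin{equation}\label{eq:low}
 N_{r,q}(w)\gtrsim|U|\,|H|^s .
\end{equation}

Let $T$ be a $\rho$-tube and put $\tau=\ell\rho$. If $\tau\le1$, then $\int_Tw\les\ell^{\,d+2-ds}\rho^{d+2}\le\rho^{ds}$. For $\tau\ge1$ we claim that
\begin{equation}\label{eq:tube}
 \int_Tw\les\ell^{-ds}\,\tau^{\,b+d-1}.
\end{equation}
Suppose first that the axis of $T$ makes an angle of at most $\frac\pi4$ with the vertical. Then $T$ has height $O(\rho^2)$, and its horizontal sections have diameter $O(\rho)$. Fubini's theorem gives
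$$\int_Tw\les\ell^{-ds}\,\tau^{d-1}\Big(1+\frac\tau a\Big)\Big(1+\frac{\min\{\tau^2,R\}}{a^2}\Big).$$
The product of the two brackets is $O(1)$ for $\tau\le a$. It is $O(\tau^3/a^3)$ for $a\le\tau\le R^{1/2}$, and $O(\tau R/a^3)$ for $\tau\ge R^{1/2}$. By the choice of $R$, it is $O(\tau^b)$ in all three ranges.

Now suppose that the angle is larger. The horizontal extent of $\tilde U$ is $O(R/\ell)$, so $T\cap\tilde U$ has height $O(\rho+R/\ell)=O(R\rho)$. Its volume is then $O((R/\ell)^dR\rho)=O(\ell^{-d-2}\tau)$. This proves \eqref{eq:tube}.

If $s\ge1$, then $b+d-1=ds$. So $[w]_s\les1$, while \eqref{eq:low} gives
$$N_{r,q}(w)\gtrsim R^{\frac16(3-s-ds(s-1))}\to\infty .$$
If $s<1$, then $b=1$. For $\tau\ge1$ we have $\int_Tw\les\ell^{-ds}\min\{\tau^d,|U|\}\le\rho^{ds}|U|^{1-s}$. So $[w]_s\les|U|^{1-s}$, and
$$|U|^{s-1}N_{r,q}(w)\gtrsim(|U||H|)^s\simeq R^{s/3}\to\infty .$$
In both cases, after normalizing, we obtain weights $w_k\le1$ with $[w_k]_s\le1$ and $N_{r,q}(w_k)\ge4^k$. The weight $\sum_{k\ge1}2^{-k}w_k$ has the required properties.
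\end{proof}

\section{Proof of Theorem~\ref{thm:main2} and Corollary~\ref{cor:Schr}}

\noindent\textbf{Proof of Theorem~\ref{thm:main2}.}
Part (ii) is Lemma~\ref{lem:lattice}, and the lower bound in (i) is Lemma~\ref{lem:Knapp}. For the upper bound, the assumptions allow us to choose $p$ with $\frac{2(n+2)}n<p<\min\{q,2s\}$. If $\tub\mu_s\le1$, then unit balls have bounded measure. So \eqref{eq:lc} and Theorem~\ref{thm:Tao} give
$$\int|Ef_1\,Ef_2|^{p/2}\,d\mu\les\|f_1\|_2^{p/2}\|f_2\|_2^{p/2}$$
for separated $f_1,f_2$. This implies \eqref{eq:bil}, and Proposition~\ref{prop:lin} applies. \qed

\medskip
\noindent\textbf{Proof of Corollary~\ref{cor:Schr}.}
The two quantities transform in the same way under translations, Galilean transformations and parabolic dilations. For the upper bound we may therefore assume $\supp\hat u_0\subset[-1,1]$. Then $e^{it\partial_x^2}u_0(x)$ is a constant multiple of $E_\phi\hat u_0(x,-2t)$ with $\phi=\xi^2/2$. We apply \eqref{eq:graph} with $r=2$, which was proved in Section~\ref{sec:suff}. For the lower bound we may assume $\rho=1$ and $v=x_0=t_0=0$. It then suffices to take for $\hat u_0$ a fixed nonnegative bump function supported near $0$. \qed

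\section*{Appendix 1 -- An incidence bound}

The following estimate was used in Step 5 of the proof of Proposition~\ref{prop:local}. Bounds of this type are known, see Fu and Ren \cite{FR}. We include a proof of the form we need.

\begin{lem}\label{lem:inc}
Let $1<u<2$ and $K_1,K_2\ge1$, and let $\delta\le\frac12$ be dyadic. Let $m,\nu$ be measures on $\Omega$ of mass at most $1$ such that $m(Q)\le K_1\ell(Q)^u$ and $\nu(Q)\le K_2\ell(Q)^{3-u}$ for all $Q\in\D_{[\delta,1]}$. Then
$$(m\times\nu)\big(\{|x+tv-a|\le\delta\}\big)\les(K_1K_2)^{1/2}\,\delta\log(1/\delta).$$
\end{lem}

\begin{proof}
Let $\chi\ge0$ be a Schwartz function with $\chi\ge1$ on $[-8,8]$ and $\hat\chi$ compactly supported. Put $\chi_\ell=\ell^{-1}\chi(\cdot/\ell)$. The left-hand side is at most
$$\delta\iint\chi(v)\,\chi_\delta(x+tv-a)\,dm\,d\nu .$$
Write $\chi_\delta=\chi_1+\sum k_\ell$, where $k_\ell=\chi_\ell-\chi_{2\ell}$ and $\ell$ runs over the dyadic numbers in $[\delta,\frac12]$. The term $\chi_1$ contributes $O(\delta)$. So it suffices to show that $\int|H|^2d\nu\les K_1K_2$ for
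$$H(v,a)=\chi(v)\int k_\ell(x+tv-a)\,dm(x,t).$$

The function $\hat k_\ell$ is supported in $|\zeta|\les1/\ell$ and satisfies $|\hat k_\ell(\zeta)|\les\ell|\zeta|$. By Plancherel's theorem in $a$ and the substitution $\zeta'=\zeta v$,
$$
 \|H\|_2^2\simeq\iint\chi(v)^2|\hat k_\ell(\zeta)|^2|\hat m(\zeta,\zeta v)|^2\,dv\,d\zeta
 \les\ell\iint_{|\zeta|\les1/\ell}\frac{|\hat m(\zeta,\zeta')|^2}{(1+\ell|\zeta'|)^{10}}\,d\zeta'\,d\zeta .
$$
On any ball of radius $1/\ell$, the integral of $|\hat m|^2$ is
$$\les\ell^{-2}\iint(1+|z-z'|/\ell)^{-10}\,dm(z)\,dm(z')\les K_1\ell^{u-2}.$$
Hence $\|H\|_2^2\les K_1\ell^{u-1}$. The spectrum of $H$ lies in a ball of radius $O(1/\ell)$. So \eqref{eq:lc} gives $\int|H|^2d\nu\les K_2\ell^{1-u}\|H\|_2^2\les K_1K_2$.
\end{proof}

\section*{Appendix 2 -- Frostman's lemma and pigeonholing}

Both lemmas in this appendix are standard.

\begin{lem}\label{lem:Frost}
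Let $\mathcal I\subset\D_\delta$ and $G:\D_{[\delta,1]}\to[0,\infty)$. Suppose that $\sum G(S)>1$ for every cover of $\mathcal I$ by disjoint squares from $\D_{[\delta,1]}$. Then there is a probability measure $\pi$ on the centres of the squares in $\mathcal I$ with $\pi(S)\le G(S)$ for all $S\in\D_{[\delta,1]}$.
\end{lem}

\begin{proof}
Put $h=G$ on $\mathcal I$ and $h=0$ on $\D_\delta\setminus\mathcal I$. For larger $S$, put $h(S)=\min\{G(S),\sum h(S')\}$, where $S'$ runs over the children of $S$. By assumption $\sum_{S\in\D_1}h(S)>1$. Distribute mass $1$ among the unit squares in proportion to $h$. Then pass the mass of each square to its children, again in proportion to $h$. By induction $\pi(S)\le h(S)\le G(S)$.
\end{proof}

\begin{lem}\label{lem:pig}
Let $\delta\to0$ along a sequence of dyadic numbers. For each $\delta$, let $(\pi_i)$ be a finite family of probability measures on $\Omega$, with weights $p_i\ge0$ of sum $1$. Let $\delta_y$ be the dyadic number in $[\delta^y,2\delta^y)$. After passing to a subsequence, there are Borel sets $\Gamma_i\subset\Omega$ with $\sum p_i\pi_i(\Gamma_i)\ge\delta^{o(1)}$, and numbers $\beta(y)\in[0,3]$ independent of $\delta$, with the following property. For each rational $y\in(0,1]$,
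$$\pi_i(Q)=\delta^{\beta(y)+o(1)}$$
uniformly in $i$ and in the squares $Q\in\D_{\delta_y}$ that meet $\Gamma_i$. Moreover, with $b=\inf_y\beta(y)/y$,
\begin{equation}\label{eq:frost}
 \pi_i(Q)\le\delta^{-o(1)}\ell(Q)^b
\end{equation}
uniformly in $i$ and in the squares $Q\in\D_{[\delta,1]}$ that meet $\Gamma_i$.
\end{lem}

\begin{proof}
Enumerate the rationals in $(0,1]$ as $y_1,y_2,\dots$, and give the pairs $(i,z)$ the probability $p_i\,d\pi_i(z)$. Let $Q_y(z)\in\D_{\delta_y}$ be the square containing $z$. The event that $\pi_i(Q_{y_j}(z))<\delta^3$ for some $j\le J$ has probability $O(J\delta)$. Sort the other pairs by the dyadic sizes of these $J$ numbers. One class has probability at least $(C\log\frac1\delta)^{-J}$, and it defines the sets $\Gamma_i$. Let $J\to\infty$ so slowly that this probability is $\delta^{o(1)}$. A diagonal argument then gives the limits $\beta(y)$.

For \eqref{eq:frost}, fix an integer $K$. Let $y\in\{0,\frac1K,\dots,1\}$ be maximal with $\delta_y\ge\ell(Q)$. Then $\pi_i(Q)\le\delta^{by-o(1)}\le\delta^{-3/K-o(1)}\ell(Q)^b$, and $K$ is arbitrary.
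\end{proof}

\end{document}
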